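\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}\newcommand{\bL}{\mathbb L}
\newcommand{\cL}{\mathcal L}\newcommand{\cK}{\mathcal K}\newcommand{\cA}{\mathcal A}
\newcommand{\sS}{\mathscr S}\newcommand{\sX}{\mathscr X}
\newcommand{\cris}{\mathrm{cris}}\newcommand{\NL}{\mathrm{NL}}\newcommand{\vv}{\mathsf v}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\disc}{disc}\DeclareMathOperator{\ind}{ind}
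\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\hgt}{ht}

\title{Counting Picard rank jumps for families of K3 surfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Consider a non-isotrivial family of K3 surfaces of generic Picard rank $22-n$ over a curve in characteristic $p>2$. We show that the number of fibers acquiring a new divisor class of norm at most $X$ has exact order $X^{n/2}$, unless the family is supersingular or its enlarged formal Brauer group splits. Nothing is assumed about the discriminant or the monodromy. We also prove asymptotic formulas for the number of new classes, with and without multiplicities, and describe their $p$-adic distribution.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper asks how often the Picard rank jumps in a one-parameter family of K3 surfaces in characteristic $p>2$. The points where it exceeds its generic value form the \emph{Noether--Lefschetz locus}, or NL locus. For a non-isotrivial complex family this locus is dense, by Green and Oguiso \cite{Voi03,Ogui03}. Tayou \cite{Tay20} counted its points of given discriminant, with multiplicity.

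In characteristic $p$ the locus can be finite. Maulik--Shankar--Tang \cite{MST22} and Tayou \cite{Tay22} proved that it is infinite for non-isotrivial, generically ordinary families. Jiang--Shankar--Yang \cite{JSY26} extended this to finite height, under a non-splitting or big monodromy hypothesis. These theorems assume that the generic Picard lattice has discriminant prime to $p$, and they give no rate of growth. We find the exact rate, for every discriminant.

Throughout, $k$ is an algebraically closed field of characteristic $p>2$.

\subsection{Split families: the obstruction in positive characteristic}
Let $\sX\to C_0$ be a smooth projective family of K3 surfaces over a smooth connected curve over $k$, with generic point $\eta$. If $\sX_\eta$ has finite height $h$, it has an enlarged formal Brauer group $\Psi$. This is the $p$-divisible group whose Dieudonn\'e crystal is the quotient of $H^2_\cris(1)$ by its part of negative slope \cite[\S8]{JSY26}.

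\begin{definition}
The family is \emph{split} if $\sX_\eta$ is supersingular, or if the connected-\'etale sequence of $\Psi$ splits over $\eta$.
\end{definition}

The exceptional families of \cite{JSY26} are split. A non-isotrivial, generically ordinary family is not \cite[\S1.2]{JSY26}.

\subsection{Results for K3 surfaces}
Put $n=22-\rk\Pic(\sX_{\bar\eta})$ and $N_s=\Pic(\sX_s)/\Pic(\sX_{\bar\eta})$. For $v\in N_s$ let $Q(v)=-\frac12(v^\perp)^2$, where $v^\perp$ is the component of $v$ orthogonal to $\Pic(\sX_{\bar\eta})$. Up to a constant factor, $Q(v)$ is the discriminant of the lattice spanned by $\Pic(\sX_{\bar\eta})$ and $v$. The NL locus is the union of the sets
\[
\NL(X)=\{s\in C_0(k): 0<Q(v)\le X\text{ for some }v\in N_s\}.
\]

\begin{theorem}\label{thm:main}
Let $\sX\to C_0$ be non-isotrivial.
\begin{enumerate}[label=\upshape(\alph*)]
\item If the family is split, its NL locus is finite.
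\item Otherwise there are $c_1,c_2>0$ such that, for all large $X$,
\[
c_1X^{n/2}\le\#\NL(X)\le c_2X^{n/2}.
\]
\end{enumerate}
\end{theorem}

So whenever the NL locus is infinite, it grows like $X^{n/2}$. This applies in particular to every family covered by the main theorems of \cite{JSY26}. Counting classes instead of points, we get an asymptotic formula.

\begin{theorem}\label{thm:pairs}
If the family is non-isotrivial and not split, there is $c>0$ such that
\[
\#\{(s,v):\sX_s\text{ is not supersingular},\ v\in N_s,\ 0<Q(v)\le X\}\sim cX^{n/2}.
\]
If moreover $n=2h+1$, then $\#\NL(X)\sim cX^{n/2}/(2\zeta(n))$.
\end{theorem}

\begin{remark}
Neither count is weighted by intersection multiplicities. This matters because the multiplicities are unbounded in characteristic $p$. We do not prove that $\#\NL(X)/X^{n/2}$ converges when $n>2h+1$. For that one would need to control the fibers with two independent classes of norm comparable to $X$, which is a question about unlikely intersections. We also do not treat $p=2$.
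\end{remark}

\subsection{Results for GSpin Shimura varieties}\label{ss:gspin}
Let $L$ be an even unimodular lattice of signature $(b,2)$. Let $\sS$ be the integral model of its GSpin Shimura variety, $\sS^\Sigma$ a toroidal compactification, and $\omega$ the Hodge bundle. The model attached to any maximal lattice maps to such an $\sS$ \cite[\S4]{AGHMP18}. So unimodularity costs nothing, provided we allow curves that lie in special divisors.

Let $C$ be a smooth projective connected curve and $\iota:C\to\sS^\Sigma_k$ a non-constant map. Assume that the generic point $\eta$ maps to a point of $\sS$ of finite height $h$. We say that $\iota$ is split if its enlarged formal Brauer group splits over $\eta$. We use the following notation.
\begin{itemize}
\item $\Lambda$ is the lattice of special endomorphisms at $\bar\eta$, which we assume to be defined over $\eta$. Put $n=b+2-\rk\Lambda$ and
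\[
\vv(X)=\sqrt{\disc\Lambda}\;\frac{(2\pi X)^{n/2}}{\Gamma(1+n/2)}.
\]
\item A point $P\in C(k)$ is \emph{interior} if it maps to $\sS$. Then $L_P$ is its lattice of special endomorphisms, and $N_P=L_P/\Lambda$, with $Q$ defined by orthogonal projection. The $\Z_p$-lattice of special endomorphisms of the $p$-divisible group is $\cL_P$.
\item For $v\in\cL_P$ and a local parameter $t$, the \emph{multiplicity} $\ell_P(v)$ is the supremum of the $r$ such that $v$ lifts modulo $t^r$. If $P$ is supersingular, put $\mu_P=\int_{\cL_P}\ell_P(v)\,dv$, using the self-dual Haar measure.
\item $U\subset C$ is the open set of interior points of height $h$. The $\cL_s$ for $s\in U$ form a lisse sheaf $T$. The quotient $\overline T=T/(\Lambda\otimes\Z_p)$ has rank $n-2h$, and $N_s\subset\overline T_s$.
\end{itemize}
For a lisse subsheaf $\Delta\subset\overline T$ of finite index, put
\[
A_\Delta(X)=\sum_{s\in U}\ \sum_{\substack{v\in N_s\cap\Delta_s\\0<Q(v)\le X}}\ell_s(v).
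\]
In \S\ref{sec:isog} we attach to $\Delta$ a sequence of curves $\iota_{\Delta,a}:C_a\to\sS^{\Sigma_a}_k$. Here $C_a$ is a finite cover of $C$, and $\iota_{\Delta,a}$ is $p$-power isogenous to $\iota$. Write $\hgt(\iota_{\Delta,a})=\deg(\iota_{\Delta,a}^*\omega)/\deg(C_a/C)$.

\begin{theorem}\label{thm:shimura}
Suppose that $\iota$ is not split.
\begin{enumerate}[label=\upshape(\alph*)]
\item The number $\delta=\deg\iota^*\omega-\sum_{P\ \mathrm{supersingular}}\mu_P$ is positive, and $A_{\overline T}(X)\sim\delta\,\vv(X)$.
\item For every $\Delta$, the limit $\widehat{\hgt}(\Delta)=\lim_{a\to\infty}p^{-ah}\hgt(\iota_{\Delta,a})$ exists and lies in $(0,\deg\iota^*\omega]$, and
\[
A_\Delta(X)\sim\frac{\widehat{\hgt}(\Delta)}{[\overline T:\Delta]}\,\vv(X).
\]
\item The number of pairs $(s,v)$ with $s\in U$, $v\in N_s$ and $0<Q(v)\le X$ is asymptotic to a positive multiple of $\vv(X)$. The number of points $s$ that occur is $\asymp X^{n/2}$.
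\end{enumerate}
\end{theorem}

The constant in (c) is given by \eqref{eq:const}. By (a) and (b), $\delta=\widehat{\hgt}(\overline T)$: the density of new classes is a canonical height.

\begin{example}
For $b=2$, the map $\iota$ is a pair of elliptic curves $E_1,E_2$ over $k(C)$. Suppose both are ordinary. Then $\iota$ is not split, by Serre--Tate theory. If they are not geometrically isogenous, there are $\asymp X^2$ places at which they acquire an isogeny of degree at most $X$. This quantifies a theorem of Chai and Oort \cite[Prop.~7.3]{CO06}.

If $E_1=E_2=E$, one may take $\iota_{\overline T,a}=(E^{(p^a)},E^{(1/p^a)})$. Its height is $\frac12(p^a+p^{-a})\deg\iota^*\omega$, so $\delta=\frac12\deg\iota^*\omega$. This agrees with the fact that half of all CM points have ordinary reduction.
\end{example}

\subsection{Outline of proof}
There are three steps.

\subsubsection{Supersingular points}
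The intersection numbers of $C$ with special divisors are essentially the coefficients of a modular form, and each supersingular point contributes a sum of theta series. We must show that these do not exhaust the total. We compare the two sides at the cusp $1/p^{2j}$, for large $j$. There the local contribution is a sum of Gauss sums, which we bound by the slopes of a convex polygon. The bound sums to exactly the local share of $\deg\iota^*\omega$, and it is strict unless $\iota$ is split.

\subsubsection{Removing multiplicities}
Classes of large multiplicity lie in a subsheaf $\Delta\subset\overline T$ of large index. After rescaling, the classes in $\Delta$ are all the classes of an isogenous curve. Comparison with a Frobenius twist bounds the height of that curve, and so bounds their number. The isogenous curves have discriminant divisible by $p$ even when $\iota$ does not.

\subsubsection{From classes to points}
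A fiber with many classes of norm at most $X$ has one of much smaller norm. Since $\rk N_s\le n-2h<n$, the count at the smaller scale shows that such fibers contribute little.

\subsection{Prior and related work}
The comparison of local and global intersection numbers goes back to \cite{CO06,Ch18}. It was developed for GSpin Shimura varieties in \cite{SSTT22,MST22,Tay22}, and Lemma \ref{lem:tail} adapts the geometry of numbers argument of those papers. The count of critical points by Moore determinants in Lemma \ref{lem:rank} is modelled on \cite[\S6]{JSY26}. The passage from local to global splitting in Lemma \ref{lem:split} is the argument of \cite[\S8]{JSY26}; see also \cite{AHS}. The growth of heights under $p$-power isogenies was used for Hilbert modular surfaces in \cite{AHS}.

Recent work goes in a different direction, for ordinary curves with discriminant prime to $p$. Jiang and Shankar \cite{JS26} show that every special divisor of large index prime to $p$ meets the curve outside a given finite set. Huang \cite{Hua26} treats indices in a square class. We know of no earlier determination of the growth of the number of distinct jumping fibers in characteristic $p$.

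\subsection{Organization of the paper}
Section \ref{sec:prelim} collects what we need about Shimura varieties. Section \ref{sec:decay} studies multiplicities, and Section \ref{sec:ss} proves the inequality at supersingular points. Parts (a) and (b) of Theorem \ref{thm:shimura} are proved in Sections \ref{sec:global} and \ref{sec:isog}. Section \ref{sec:end} proves part (c) and the theorems on K3 surfaces.

\section{Preliminaries on orthogonal Shimura varieties}\label{sec:prelim}

\subsection{Basic setup}
Keep the notation of \S\ref{ss:gspin}, and write $\deg\omega$ for $\deg\iota^*\omega$. It is positive, as $\omega$ is ample on the minimal compactification. Put $W=W(k)$, $K=W[1/p]$ and $\kappa=(b+2)/2$. Unimodularity gives $\kappa\equiv2\bmod4$.

Replacing $L$ by $L\oplus E_8$ adds a summand $E_8$ to $\Lambda$ and to each $L_P$, and changes none of our counts. So we assume $b\ge10$. We take $\Sigma$ smooth and, as in \cite{Tay22}, so fine that $C$ meets the boundary only in strata of codimension one.

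The Kuga--Satake abelian scheme $\cA$ comes with self-dual quadratic sheaves $\bL_l$ (for $l\neq p$), $\bL_{\mathrm{dR}}$ and $\bL_\cris$ inside the endomorphisms of its cohomology, and $\omega=\Fil^1\bL_{\mathrm{dR}}$. Special endomorphisms at a geometric point form a positive definite lattice, saturated in each $\bL_l$ and in $\bL_\cris^{\varphi=1}$. See \cite{MP16,AGHMP18}. We use the following known results.

\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} A special endomorphism, of $\cA$ or of $\cA[p^\infty]$, lifts across a square-zero thickening if and only if its crystalline realization there is orthogonal to $\Fil^1$ \cite[\S5]{MP16}.
\item\label{S2} The stack $Z(m)$ of special endomorphisms of norm $m$ is flat over $\Z_{(p)}$, and finite and unramified over $\sS$. \'Etale locally it is a disjoint union of Cartier divisors. The obstruction in \ref{S1} identifies its normal bundle with $\omega^{-1}$ \cite[\S\S6--7]{HMP20}.
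\item\label{S3} At a supersingular point, $L_P$ has rank $b+2$ \cite[\S7.2]{HP17}. Hence it is self-dual away from $p$, and $L_P\otimes\Z_p=\cL_P$.
\item\label{S4} The Dieudonn\'e crystal of $\cA$ extends to a logarithmic $F$-crystal on $\sS^\Sigma_k$, functorially in the degenerating abelian scheme. The direct summand $\bL_\cris$ and its Hodge line $\omega$ extend with it \cite[\S\S1.3, 4.3]{MP19}.
\item\label{S5} One can add to the closures $\overline{Z(m)}$ boundary divisors with coefficients $o(m^{b/2})$, so that $-\omega+\sum_{m>0}\overline{Z(m)}q^m$ becomes a modular form of weight $\kappa$ and level one with values in $\Pic(\sS^\Sigma)_\R$. This is \cite[Thm.~3.1, Prop.~4.13]{Tay22}, which builds on \cite{BZ22,HMP20}.
\item\label{S6} Let $x$ be a geometric point of $\sS_k$, and $\gamma$ a self-quasi-isogeny of $\cA_x[p^\infty]$ preserving the crystalline tensors. There are a point $x'$ and a tensor-preserving $p$-power quasi-isogeny between $\cA_x$ and $\cA_{x'}$ under which $\mathbb D(\cA_{x'})=\gamma\,\mathbb D(\cA_x)$. This follows from the product structure of Newton strata \cite[\S4]{Ham19}; see also \cite[Prop.~1.4.4]{Kis17}.
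\end{enumerate}

\subsection{The K3 crystal along the curve}\label{ss:crystal}
At a geometric point, $\Fil^i\bL_{\mathrm{dR}}$ is the reduction of $\{x\in\bL_\cris:\varphi x\in p^i\bL_\cris\}$. If the point has height $h$, the Newton--Hodge decomposition \cite{Kat79} reads
\begin{equation}\label{eq:NH}
\bL_\cris=M_-\oplus M_0\oplus M_+,
\end{equation}
with slopes $-1/h,0,1/h$. Here $M_0$ is self-dual, $M_+$ is dual to $M_-$, and $M_-$ has a basis with $\varphi x_i=x_{i+1}$ for $i<h$ and $\varphi x_h=p^{-1}x_1$. The Hodge line lies in $M_+/p$. The operator $\Phi=p\varphi^h$ is integral, and it induces a bijection on $\gr^{-1}\bL_{\mathrm{dR}}$.

Over $U$, the $M_-$ form a subcrystal $\bL_-$. The unit-root crystal $\bL_-^\perp/\bL_-$ corresponds to $T$, and $\bL_\cris/\bL_-$ is the Dieudonn\'e crystal of $\Psi$. The decomposition \eqref{eq:NH} exists over the perfection of $U$ \cite[\S\S2.4--2.5]{Kat79}.

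Let $P\in C(k)$ have local parameter $t$. Put $R=W[\![t]\!]$ with $\sigma(t)=t^p$, and let $M$ be the value of $\bL_\cris$ on $R$. At a boundary point we use \ref{S4} to define it. Let $e\in M$ lift a generator of $\omega$. If $\Omega$ is an algebraic closure of $k(\!(t)\!)$, then $R\cap pW(\Omega)=pR$. So \emph{integrality and congruences modulo $p$ can be checked over $W(\Omega)$}, where \eqref{eq:NH} is available. In particular $\Phi M\subset M$, and
\begin{equation}\label{eq:hasse}
\langle e,\Phi x\rangle\equiv H\,\sigma^h\langle e,x\rangle\pmod p\qquad(x\in M)
\end{equation}
for some $H\in R\setminus pR$. The reductions of the $H$ glue to a section of $\iota^*\omega^{p^h-1}$, the Hasse invariant of \cite{Ogu01}. Let $h_P$ be its order at $P$, and put $c_P=h_P/(p^h-1)$. An interior point lies in $U$ exactly when $h_P=0$, and
\begin{equation}\label{eq:cP}
c_P\ge0,\qquad\sum_{P\in C}c_P=\deg\omega.
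\end{equation}

\subsection{Special divisors and the boundary}

\begin{lemma}\label{lem:degree}
To each boundary point $P$ one can attach a positive definite lattice $L_P\supset\Lambda$ of rank less than $b+2$, and a function $\ell_P:L_P\to\Z_{\ge0}\cup\{\infty\}$, such that the following holds. For every $P\in C(k)$ the sets $L_{P,r}=\{v\in L_P:\ell_P(v)\ge r\}$ are subgroups with intersection $\Lambda$, and
\[
\deg\iota^*\overline{Z(m)}=\sum_{P\in C}\ \sum_{\substack{v\in L_P\setminus\Lambda\\Q(v)=m}}\ell_P(v)\;-\;\#\{v\in\Lambda:Q(v)=m\}\cdot\deg\omega.
\]
\end{lemma}

\begin{proof}
Near an interior point, the branches of $Z(m)$ are indexed by the $v\in L_P$ of norm $m$. Those with $v\in\Lambda$ contain $C$ and have normal bundle $\omega^{-1}$. The others meet $C$ with multiplicity $\ell_P(v)$. It suffices to extend this description across the boundary.

Let $P$ be a boundary point, over the cusp given by a primitive isotropic sublattice $I\subset L$. Let $Y$ be the spectrum of the complete local ring of $\sS^\Sigma_W$ at $\iota(P)$, and $Y^\circ$ the complement of the boundary. By \cite[\S2]{Tay22} there are a positive definite lattice $L_P\subset I^\perp/I$, a one-dimensional smooth group scheme $\mathcal G/Y$, and a homomorphism $z:L_P\to\mathcal G(Y)$, such that
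\[
\overline{Z(m)}|_Y=\sum_{\lambda\in L_P,\ Q(\lambda)=m}Z_\lambda,\qquad Z_\lambda=\{z(\lambda)=0\}.
\]
If $\rk I=2$, then $L_P=I^\perp/I$ and $\mathcal G$ is an elliptic curve. If $\rk I=1$, then $L_P$ is the orthogonal complement of a ray of $\Sigma$ and $\mathcal G=\mathbb G_m$. Each $Z_\lambda$ is pulled back from a $W$-flat divisor on the boundary stratum. Over $\mathbb C$, it is the image of the hyperplanes $v^\perp$ with $v\in I^\perp$ lifting $\lambda$. Define $\ell_P(\lambda)$ to be the order of vanishing of $z(\lambda)$ along $C$ at $P$.

On $Y^\circ$, the $2$-adic sheaf $\bL_2$ has an isotropic subsheaf $\mathbb I$ with constant quotient $\mathbb I^\perp/\mathbb I=(I^\perp/I)\otimes\Z_2$. Every component of every $Z_\lambda$ meets the boundary in characteristic zero. So the complex description shows that, on each connected component of $Z(m)_{Y^\circ}$, the special endomorphism lies in $\mathbb I^\perp$ and has a constant image $\lambda\in L_P$. Two special endomorphisms at a geometric point with the same image differ by an isotropic one, so they are equal. The part of $Z(m)_{Y^\circ}$ with image $\lambda$ is therefore a closed subscheme of $Y^\circ$. By flatness it is $Z_\lambda\cap Y^\circ$. In particular $\Lambda$ is identified with $\{\ell_P=\infty\}$.

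By \ref{S2}, the normal bundle of $Z_\lambda$ is $\omega^{-1}$ over $Y^\circ$. Over $\mathbb C$ this isomorphism is given by pairing $v$ with the standard generator of $\omega$ at the cusp. The resulting function is a logarithm of $z(\lambda)$ in $\mathcal G$, so the isomorphism extends across the boundary in characteristic zero. The remaining locus has codimension two in the Cohen--Macaulay scheme $Z_\lambda$, so it extends everywhere.
\end{proof}

From now on $N_P=L_P/\Lambda$ for every $P$, and $N_{P,r}=L_{P,r}/\Lambda$. The rank of $N_P$ is $n$ at supersingular points and is smaller elsewhere.

\section{Decay of special endomorphisms}\label{sec:decay}

\subsection{A formula for the multiplicity}
Fix an interior point $P$ and write $\cL=\cL_P$, $\ell=\ell_P$ and $V=\cL[1/p]$. Each $v\in V$ extends uniquely to a horizontal section $\tilde v\in M\otimes_RK[\![t]\!]$, and $\varphi\tilde v=\tilde v$. Write $\alpha(v)=\langle e,\tilde v\rangle=\sum_r\alpha_r(v)t^r$.

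\begin{lemma}\label{lem:decay}
Let $v\in\cL$.
\begin{enumerate}[label=\upshape(\alph*)]
\item $\ell(v)=\inf\{r:\alpha_r(v)\notin pW\}$.
\item The first non-integral coefficient of $\tilde v$, in a basis of $M$, is in degree $p\,\ell(v)$.
\item $\ell(pv)\ge p^h\ell(v)$. If $\ell(v)>h_P$, then $\ell(pv)=p^h\ell(v)+h_P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\alpha_0(v)\in pW$. Suppose that $v$ lifts to $k[t]/t^r$. The divided power envelope of $(t^r)\subset R$ embeds in $K[\![t]\!]$. The realization of the lift over this envelope is horizontal, so it is $\tilde v$. The map from the envelope to $k[t]/t^{r+1}$, with trivial divided powers on $(t^r)$, reduces a series modulo $(p,t^{r+1})$. Now apply \ref{S1} and induct on $r$.

(b) Choose $e'\in M$ with $\langle e,e'\rangle=1$, and put $f=p\varphi(e')$. The description of $\Fil^0$ shows that $f$ is part of a basis of $M$, and that
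\[
\varphi(x)=p^{-1}\sigma\langle e,x\rangle f+\varphi_0(x)
\]
with $\varphi_0:M\to M$ a $\sigma$-linear map. Thus $p^{-1}\sigma(\alpha(v))f=\tilde v-\varphi_0\tilde v$. If $\tilde v$ is first non-integral in degree $\nu\in[1,\infty]$, then $\varphi_0\tilde v$ is integral below degree $p\nu$. So the right side is first non-integral in degree $\nu$. By (a), the left side is first non-integral in degree $p\,\ell(v)$.

(c) By \eqref{eq:hasse}, $p\alpha(v)=\langle e,\Phi\tilde v\rangle=H\sigma^h(\alpha(v))+p\vartheta(\tilde v)$ for a $\sigma^h$-linear map $\vartheta:M\to R$. By (b), both $\sigma^h(\alpha(v))$ and $\vartheta(\tilde v)$ are integral below degree $p^{h+1}\ell(v)$. Reducing modulo $p$ in this range and using (a) gives both claims.
\end{proof}

For $v\in V$ define $\hat\ell(v)=\lim_jp^{-hj}\ell(p^jv)$, and put $\cL^+=\{v\in\cL:\ell(v)>h_P\}$. Then
\begin{equation}\label{eq:hat}
\hat\ell(pv)=p^h\hat\ell(v),\qquad\ell\le\hat\ell\ \text{ on }\cL,\qquad\hat\ell=\ell+c_P\ \text{ on }\cL^+.
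\end{equation}
In particular $\hat\ell=\ell$ on $\cL$ when $P\in U$. The function $\hat\ell^{-1/h}$ is an ultrametric seminorm on $V$. Let $\cK_P=\{\hat\ell=\infty\}$ be its kernel.

\subsection{Endomorphisms that never decay}

\begin{lemma}\label{lem:split}
Let $P$ be an interior point.
\begin{enumerate}[label=\upshape(\alph*)]
\item $\cK_P$ embeds isometrically in a non-degenerate quadratic space of dimension $b+2-2h$.
\item If $\dim\cK_P=b+2-2h$, then $\iota$ is split.
\item If $\iota$ is split and $P\in U$, then $\ell_P\equiv\infty$, and so $N_P=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $v\in\cK_P$, then $\ell(p^jv)=\infty$ for large $j$ by \eqref{eq:hat}. So $\tilde v\in M[1/p]$ by Lemma \ref{lem:decay}(b). Being fixed by $\varphi$, it gives an element of $T_{\bar\eta}[1/p]$. This proves (a).

In case (b), the $\tilde v$ split $\bL_-^\perp\to\bL_-^\perp/\bL_-$ over $k(\!(t)\!)$ after inverting $p$. By duality and Dieudonn\'e theory, $\Psi$ splits up to isogeny over $k(\!(t)\!)$. A $p$-divisible group over a field $F$ has split connected-\'etale sequence exactly when all its $\bar F$-points are separable over $F$. This property is invariant under isogenies, and it descends along separable extensions such as $k(\!(t)\!)/k(C)$. So $\iota$ is split.

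In case (c), the splitting extends over $k[\![t]\!]$ by \cite{dJ98}. The unit-root part of $M$ is then a constant direct summand, so every $\tilde v$ with $v\in\cL$ is integral. Apply Lemma \ref{lem:decay}(b).
\end{proof}

Since Frobenius is an isogeny, the proof of (b) also shows that being split is unaffected by finite covers of the base.

\subsection{Generic multiplicities}

\begin{lemma}\label{lem:generic}
There are lisse subsheaves $\overline T=\Delta_1\supset\Delta_2\supset\cdots$ of finite index such that
\[
\Delta_{r,s}\subset\{v\in\overline T_s:\ell_s(v)\ge r\}\qquad\text{for all }s\in U.
\]
For each $r$, equality holds for all but finitely many $s$. If $\iota$ is not split, then $[\overline T:\Delta_r]\to\infty$.
\end{lemma}

\begin{proof}
Work on an affine open subset of $U$ with an \'etale coordinate $t$, and on its formal lift with $\sigma(t)=t^p$. Let $\nabla$ be the covariant derivative along $d/dt$. By Lemma \ref{lem:decay}(a) and Taylor's formula, $\ell_s(v)\ge r$ if and only if
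\[
\langle\nabla^ie,v\rangle\in i!\,pW\qquad(0\le i<r)
\]
at the Teichm\"uller lift of $s$. This depends only on $v$ modulo $p^r$. Over the perfection of the finite \'etale group scheme $T/p^r$, the tautological section defines an element of $M_0/p^r$. The condition is then the vanishing of finitely many Witt components, so it defines a closed subset of $T/p^r$.

Its one-dimensional components form an open and closed subgroup scheme containing the image of $\Lambda$. This defines $\Delta_r$. If the indices were bounded, $\ell_s$ would be infinite on a sublattice of finite index in $T_s$, and $\iota$ would be split by Lemma \ref{lem:split}(b).
\end{proof}

\section{Gauss sums: supersingular points}\label{sec:ss}

In this section $P$ is supersingular, so $\dim V=b+2$. Write $c=c_P>0$, $\cK=\cK_P$ and $\cL_r=\{v\in\cL:\ell(v)\ge r\}$.

Fix a character $\psi$ of $\Q_p$ with kernel $\Z_p$. For a submodule $G\subset V$ put $G^\vee=\{w\in V:\langle w,G\rangle\subset\Z_p\}$. If $G$ is compact, let $g(G)$ be the mean of $\psi\circ Q$ over $G$, and put $\ind(G)=[G:G\cap G^\vee]$. The index $\ind(G)$ increases with $G$. Expanding $|g(G)|^2$ gives
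\begin{equation}\label{eq:gauss}
|g(G)|\le\ind(G)^{-1/2}.
\end{equation}

\begin{theorem}\label{thm:local}
If $\iota$ is not split, then for all large $j$,
\[
\operatorname{Re}\sum_{r\ge1}g(p^j\cL_r^\vee)>-c_P,
\]
and the series converges absolutely.
\end{theorem}

\subsection{The polygon}
For $y>0$ put
\[
D_y=\{\hat\ell>y\}^\vee,\qquad D_{y-}=\{\hat\ell\ge y\}^\vee,\qquad\gr_y=D_y/D_{y-}.
\]
The $D_y$ are lattices in $\cK^\perp$. They increase with $y$, their jumps are discrete in $\R_{>0}$, and $D_{p^hy}=p^{-1}D_y$. Each $\gr_y$ is an $\F_p$-vector space. Define
\[
S=\{(x,y)\in\R_{>0}^2:\langle D_x,D_y\rangle\not\subset\Z_p\}.
\]
This set is non-empty. Otherwise $\cK^\perp$ would be totally isotropic, hence equal to the radical of $\cK$. A non-degenerate space containing $\cK$ would then have dimension at least $\dim\cK+\dim\cK^\perp=b+2$, contrary to Lemma \ref{lem:split}(a).

The set $S$ is symmetric, stable under increasing either coordinate, and invariant under $(x,y)\mapsto(p^{-h}x,p^hy)$. The product $xy$ is bounded away from zero on it. So its convex hull is $\{x\ge\beta(y)\}$ for a positive, decreasing, convex, piecewise linear function $\beta$ with $\beta(p^hy)=p^{-h}\beta(y)$. Let $y_P$ be the fixed point of $\beta$. Then
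\begin{equation}\label{eq:beta}
\int_{y_P}^\infty|\beta'(y)|\,dy=y_P,\qquad|\beta'(y)|\asymp y^{-2},\qquad Q(D_y)\subset\Z_p\ \text{ for }y<y_P.
\end{equation}

To relate this to the $\cL_r$, put $G_j(y)=p^j\{v\in\cL:\ell(v)>p^{hj}y-c\}^\vee$ for $y\ge p^{-hj}c$. Dualizing \eqref{eq:hat} gives
\begin{equation}\label{eq:G}
G_j(y)\subset D_y+p^j(\cL^+)^\vee,\qquad\text{with equality if }p^{hj}y-c\ge h_P.
\end{equation}

\subsection{Critical points}
For $i\in\Z$, call $(x,y)\in S$ \emph{$i$-critical} if it minimizes $p^ix+y$ on $S$. There are finitely many such points, and each is minimal in $S$. Hence $p\langle\ ,\ \rangle$ induces a non-zero pairing $B_{x,y}:\gr_x\times\gr_y\to\F_p$. Call $z\in\gr_y\otimes k$ \emph{generic} if no non-zero $\F_p$-linear form on $\gr_y$ vanishes at $z$.

\begin{lemma}\label{lem:cancel}
Let $i_0\ge0$. There are generic vectors $z_y\in\gr_y\otimes k$ such that, for $|i|\le i_0$,
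\[
\sum_{(x,y)\ i\text{-critical}}B_{x,y}(\sigma^iz_x,z_y)=0.
\]
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $0\le i\le i_0$. Horizontal sections identify $M\otimes K[\![t]\!]$ with $V\otimes K[\![t]\!]$, and $\varphi$ with $1\otimes\sigma$. Write $p^{-1}e=\sum_r\epsilon_rt^r$ with $\epsilon_r\in V\otimes K$. By Lemma \ref{lem:decay}(a), $\langle\epsilon_r,v\rangle$ lies in $W$ if $\ell(v)>r$, and does not if $\ell(v)=r$.

Take $j$ large and put $y(r)=p^{-hj}(r+c)$. Then $p^j\epsilon_r\in G_j(y(r))\otimes W$. By \eqref{eq:G}, it is congruent modulo $p^j(\cL^+)^\vee\otimes W$ to some $\epsilon'_r\in D_{y(r)}\otimes W$.

Let $y$ be one of the finitely many coordinates of the critical points in question. Each of the finitely many non-zero linear forms on $\gr_y$ is $p\langle\ ,v\rangle$ for some $v$ with $\hat\ell(v)=y$. For $j$ large, $p^jv\in\cL^+$. So $y=y(r)$ with $r=\ell(p^jv)$, and
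\[
\langle\epsilon'_r,v\rangle\equiv\langle\epsilon_r,p^jv\rangle\not\equiv0\pmod W.
\]
Thus the image $z_y$ of $\epsilon'_r$ in $\gr_y\otimes k$ is generic.

Once $2j\ge i_0+2$, the series $p^{2j-2}\langle\varphi^ie,e\rangle$ lies in $R$. Let $m_i$ be the minimum of $p^ix+y$ on $S$. One coefficient of this series is
\[
\sum_{p^iy(r)+y(r')=m_i}\langle\sigma^ip^j\epsilon_r,\,p^j\epsilon_{r'}\rangle.
\]
Here $y(r),y(r')\le m_i$. For $j$ large, $p^j(\cL^+)^\vee$ pairs integrally with itself and with $D_{m_i}$. So modulo $W$ we may replace each $p^j\epsilon_r$ by $\epsilon'_r$. Terms with $(y(r),y(r'))\notin S$ are then integral. The remaining terms correspond to the $i$-critical points, and integrality of their sum is the stated relation.
\end{proof}

\begin{lemma}\label{lem:rank}
If $\beta$ is differentiable at $u$, then $\ind(D_u)^{-1/2}\le|\beta'(u)|$.
\end{lemma}

\begin{proof}
We may assume that $p^{-i_0-1}\le|\beta'(u)|<p^{-i_0}$ with $i_0\ge0$. For $|i|\le i_0$, the function $p^i\beta(y)+y$ is strictly increasing for $y\ge u$. So every $i$-critical point has $y\le u$ and, by symmetry, $x\le u$. List all these points as $(x_\nu,y_\nu)$ for $1\le\nu\le w$, with $x_1<\dots<x_w$. Let $r_\nu\ge1$ be the rank of $B_\nu=B_{x_\nu,y_\nu}$.

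The order of the image of $D_u\to\operatorname{Hom}(D_u,\Q_p/\Z_p)$ is $\ind(D_u)$. Restriction to $D_{y_\nu}$ kills the image of $D_{x_\nu-}$ and maps that of $D_{x_\nu}$ onto a group of order $p^{r_\nu}$. Hence $\ind(D_u)\ge p^{\sum r_\nu}$.

At most $w-1$ values of $i$ have more than one critical point, since each such value gives a different edge of the polygon. The values of $i$ whose only critical point is $(x_\nu,y_\nu)$ are consecutive. We claim there are fewer than $r_\nu$ of them.

Write $B_\nu=\sum_{l=1}^{r_\nu}f_l\otimes f'_l$, with the $f_l$ independent and the $f'_l$ independent. For each such $i$, Lemma \ref{lem:cancel} gives
\[
\sum_lf_l(z_{x_\nu})^{p^i}f'_l(z_{y_\nu})=0.
\]
By genericity, the $f_l(z_{x_\nu})$ are linearly independent over $\F_p$ and the $f'_l(z_{y_\nu})$ are non-zero. The Moore determinant of the former does not vanish, so the relation cannot hold for $r_\nu$ consecutive $i$. This proves the claim.

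Altogether $2i_0+1\le(w-1)+\sum(r_\nu-1)$. So $\sum r_\nu\ge2i_0+2$, and $\ind(D_u)^{-1/2}\le p^{-i_0-1}$.
\end{proof}

\subsection{The local estimates}

\begin{lemma}\label{lem:mu}
We have $\mu_P=\sum_{r\ge1}[\cL_r^\vee:\cL_r]^{-1/2}\le2y_P$.
\end{lemma}

\begin{proof}
The equality holds because $[\cL_r^\vee:\cL_r]^{-1/2}=\vol(\cL_r)$. As $\ell\le\hat\ell$, the dual of the integral lattice $\{\ell>y\}$ contains $D_y$. So $\vol\{\ell>y\}\le\ind(D_y)^{-1/2}\le\min(1,|\beta'(y)|)$. Integrate over $y>0$ using \eqref{eq:beta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
The sum equals $p^{hj}\int_{p^{-hj}c}^\infty g(G_j(y))\,dy$. Let $j$ be large. By \eqref{eq:beta} and \eqref{eq:G}, $Q$ is integral on $G_j(y)$ for all $y<y_P$, so the integrand is $1$ there. For $y>y_P$ we have $G_j(y)\supset D_y$, so $|g(G_j(y))|\le|\beta'(y)|$ by \eqref{eq:gauss} and Lemma \ref{lem:rank}. The real part of the sum is therefore at least
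\[
p^{hj}\Big(y_P-p^{-hj}c-\int_{y_P}^\infty|\beta'(y)|\,dy\Big)=-c.
\]

It remains to see that this is strict. By Lemma \ref{lem:split}, $d=\dim\cK^\perp>2h$. Any lattice $G\subset V$ satisfies $\ind(G)\ge\vol(G)/\vol(G^\vee)=\vol(G)^2$. For fixed $j$, \eqref{eq:G} gives $\vol G_j(y)\gg y^{d/h}$ as $y\to\infty$. Hence $|g(G_j(y))|\ll y^{-d/h}$, which is smaller than $|\beta'(y)|$ for large $y$.
\end{proof}

\section{Arithmetic intersection theory}\label{sec:global}

\subsection{The global count}
Let $q=e^{2\pi i\tau}$ and $y=\operatorname{Im}\tau$. For $P\in C(k)$ put
\[
F_P(\tau)=\sum_{v\in L_P\setminus\Lambda}\ell_P(v)q^{Q(v)},\qquad A_P(X)=\sum_{\substack{0\ne v\in N_P\\Q(v)\le X}}\ell_P(v).
\]
Since $\rk\Lambda<2\kappa$, Lemma \ref{lem:degree} and \ref{S5} give
\begin{equation}\label{eq:mod}
\sum_PF_P(\tau)=\Theta(\tau)+o(y^{-\kappa})\qquad(y\to0),
\end{equation}
uniformly in $\operatorname{Re}\tau$. Here $\Theta$ is a modular form of weight $\kappa$ and level one, with constant term $-\deg\omega$. Poisson summation on $\Lambda$ gives, uniformly in $P$ and in the coset $\bar v\in N_P$,
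\begin{equation}\label{eq:coset}
\sum_{v\in\bar v}e^{-2\pi yQ(v)}=(1+o(1))\,(\disc\Lambda)^{-1/2}\,y^{n/2-\kappa}\,e^{-2\pi yQ(\bar v)}.
\end{equation}
As $\kappa\equiv2\bmod4$, we have $\Theta(iy)\sim y^{-\kappa}\deg\omega$. So the Laplace--Stieltjes transform of $\sum_PA_P$, evaluated at $2\pi y$, is asymptotic to $\sqrt{\disc\Lambda}\,y^{-n/2}\deg\omega$. Karamata's Tauberian theorem yields
\begin{equation}\label{eq:total}
\sum_PA_P(X)\sim\deg\omega\cdot\vv(X).
\end{equation}
In particular the jumps of the left side are $o(X^{n/2})$. Thus
\begin{equation}\label{eq:liouville}
\ell_P(v)=o(Q(v)^{n/2})\qquad\text{as }Q(v)\to\infty\text{ in }N_P.
\end{equation}

\subsection{The contribution of one point}

\begin{lemma}\label{lem:tail}
Fix $P\in C(k)$ and $\varepsilon>0$. If $r_0$ is large, then for all $X>0$,
\[
\sum_{r>r_0}\#\{0\ne v\in N_{P,r}:Q(v)\le X\}\le\varepsilon X^{n/2}.
\]
Consequently $A_P(X)\sim\mu_P\vv(X)$ if $P$ is supersingular, and $A_P(X)=o(X^{n/2})$ otherwise.
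\end{lemma}

\begin{proof}
The $N_{P,r}$ have trivial intersection. So for large $r$ they are torsion-free, and the minimum $\lambda_r$ of $Q^{1/2}$ on $N_{P,r}\setminus0$ tends to infinity. Given $\varepsilon'>0$, \eqref{eq:liouville} shows that $r\le\varepsilon'\lambda_r^n$ for all large $r$.

Put $Y=X^{1/2}$. The $r$th term vanishes unless $\lambda_r\le Y$, which forces $r\le\varepsilon'Y^n$. In that case the usual bound by successive minima shows that the term is
\[
\ll(Y/\lambda_r)^{n-1}+Y^n/\operatorname{covol}(N_{P,r}).
\]
The second summand is needed only when the rank is $n$, that is, when $P$ is supersingular. The first summands add up to
\[
\ll\sum_{r\le\varepsilon'Y^n}Y^{n-1}(\varepsilon'/r)^{(n-1)/n}\ll\varepsilon'Y^n.
\]
The second add up to $O(Y^n)$ times a tail of the convergent series in Lemma \ref{lem:mu}. This proves the inequality.

For the last statement, count lattice points for each $r\le r_0$. At a supersingular point, \ref{S3} shows that the count is asymptotic to $[\cL_r^\vee:\cL_r]^{-1/2}\vv(X)$. Elsewhere the rank is less than $n$.
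\end{proof}

\subsection{Local-global comparison}

\begin{proof}[Proof of Theorem \ref{thm:shimura}(a)]
The set $C\setminus U$ is finite. So \eqref{eq:total} and Lemma \ref{lem:tail} give $A_{\overline T}(X)=(\delta+o(1))\vv(X)$, and $\delta\ge0$. Suppose that $\delta=0$. By \eqref{eq:coset} and the bound $|F_P(\tau)|\le F_P(iy)$, formula \eqref{eq:mod} then remains true when the sum is restricted to supersingular $P$.

Let $N=p^{2j}$. For a function $F$ on the upper half plane, define its constant term at the cusp $1/N$, when it exists, by
\[
\operatorname{ct}(F)=\lim_{u\to\infty}(1+iNu)^{-\kappa}F\Big(\frac{iu}{1+iNu}\Big).
\]
If $|F|\le\varepsilon y^{-\kappa}$ for small $y$, the expression inside the limit is eventually $O_N(\varepsilon)$. By modularity, $\operatorname{ct}(\Theta)=-\deg\omega$.

For a positive definite even lattice $L'$ of rank $2\kappa$, the theta inversion formula shows that $\operatorname{ct}(\theta_{L'})$ is the mean of $e^{-2\pi iNQ}$ over $L'^\vee/L'$. For $L'=L_{P,r}$ this mean is $g(p^j\cL_{P,r}^\vee)$ by \ref{S3}, with $\psi(x)=e^{-2\pi ix}$ on $\Z[1/p]$.

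Now $F_P=\sum_r(\theta_{L_{P,r}}-\theta_\Lambda)$ and $\operatorname{ct}(\theta_\Lambda)=0$. By Lemma \ref{lem:tail} and \eqref{eq:coset}, we may take constant terms termwise. Thus
\[
-\deg\omega=\sum_{P\ \mathrm{supersingular}}\ \sum_{r\ge1}g(p^j\cL_{P,r}^\vee).
\]
If there is no supersingular point, this contradicts $\deg\omega>0$. Otherwise, for large $j$, it contradicts Theorem \ref{thm:local} and \eqref{eq:cP}.
\end{proof}

\section{Isogenies and $p$-adic distribution}\label{sec:isog}

In this section $\iota$ is not split. Adding copies of $E_8$, we assume that $\Lambda\otimes\Z_p$ contains $n$ mutually orthogonal hyperbolic planes, with standard bases $u_i,u_i^*$. We identify lisse sheaves with their stalks at $\bar\eta$.

\subsection{The isogenous curves}
Let $\Delta\subset\overline T$ have finite index, and take $a$ with $p^a\overline T\subset\Delta$. Put $\Delta'=p^{-a}\Delta$, so that $\overline T\subset\Delta'\subset p^{-a}\overline T$. Let $T_1\subset T$ be the orthogonal complement of the hyperbolic planes. Choose $w_1,\dots,w_n\in p^{-a}T_1$ whose images generate $\Delta'$. The formulas
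\begin{gather*}
\gamma u_i^*=p^au_i^*,\qquad\gamma w=w-p^a\sum_i\langle w,w_i\rangle u_i^*\quad(w\in T_1),\\
\gamma u_i=p^{-a}u_i+w_i-\frac{p^a}2\sum_j\langle w_i,w_j\rangle u_j^*
\end{gather*}
define an element $\gamma\in\mathrm{SO}(T[1/p])$. The lattice $T'=\gamma T$ is self-dual, and its image in $\overline T[1/p]$ is $\Delta'$. It lies in $p^{-a}T$, so by duality it contains $p^aT$.

Lift $\gamma$ to $\mathrm{GSpin}(T[1/p])$. This group acts on $\cA_{\bar\eta}[p^\infty]$ by tensor-preserving quasi-isogenies, through the Clifford algebra of $T$. By \ref{S6} we obtain a finite cover $C_a\to C$ and a map $\iota'=\iota_{\Delta,a}$ on $C_a$, isogenous to $\iota$, whose K3 crystal at the geometric generic point is
\begin{equation}\label{eq:Mprime}
M_-\oplus M_0'\oplus M_+,\qquad M_0'\text{ spanned by }T'.
\end{equation}
Only these properties of $\iota'$ and $T'$ will be used.

Primes will denote the objects attached to $\iota'$. Isogenous abelian varieties have the same places of good reduction, and the quasi-isogeny extends over them. So over $C_a$, the maps $\iota$ and $\iota'$ have the same interior points and the same heights at those points. They also have the same spaces $M[1/p]$, $L_P[1/p]$ and $\cL_P[1/p]$.

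\begin{lemma}\label{lem:isog}
Over $C_a$ we have $\hat\ell'_P=\hat\ell_P$ at every interior point. Moreover $\hgt(\iota')\le p^{ah}\deg\omega$.
\end{lemma}

\begin{proof}
We check inclusions over $W(\Omega)$, as in \S\ref{ss:crystal}. By \eqref{eq:NH} and \eqref{eq:Mprime}, $\Phi^aM\subset M'$ and $\Phi^aM'\subset M$. Since $\Phi^a\tilde v=p^a\tilde v$, Lemma \ref{lem:decay}(b) gives $\ell'(p^av)\ge p^{ah}\ell(v)$ for $v\in\cL_P$. Hence $\hat\ell'\ge\hat\ell$, and equality follows by symmetry.

Let $M''$ be the pullback of $M$ by the $ah$-th power of Frobenius, embedded in $M[1/p]$ by $\varphi^{ah}$. Its Hodge line is $\iota^*\omega^{p^{ah}}$. Over $W(\Omega)$,
\[
M''=p^{-a}M_-\oplus M_0\oplus p^aM_+.
\]
So multiplication by $p^a$ maps $M'$ into $M''$ at every point of $C_a$, including boundary points by \ref{S4}. Modulo $p$ this gives a map of vector bundles on $C_a$.

Over $W(\Omega)$ the map commutes with $\varphi$ and is an isomorphism on the parts of positive slope. So at the generic point it identifies the Hodge lines. We obtain a non-zero map $\iota'^*\omega\to\iota^*\omega^{p^{ah}}$ on $C_a$, and the inequality follows.
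\end{proof}

\subsection{Counting in a sublattice}

\begin{proof}[Proof of Theorem \ref{thm:shimura}(b)]
By Lemmas \ref{lem:isog} and \ref{lem:split}, $\iota'$ is neither split nor constant. So part (a) applies to it. Let $\delta_a>0$ be the resulting constant divided by $\deg(C_a/C)$.

At a point over $s\in U$ we have $N'_s=N_s[1/p]\cap\Delta'_s=p^{-a}(N_s\cap\Delta_s)$. By Lemma \ref{lem:isog}, the multiplicity of $p^{-a}v$ there is $p^{-ah}\ell_s(v)$ times the ramification index.

The lattices $\Lambda$ and $\Lambda'$ agree away from $p$. As $T$ and $T'$ are self-dual, the $p$-parts of their discriminants are $[\overline T:\overline T^\vee]$ and $[\Delta':\Delta'^\vee]$. Hence
\[
\sqrt{\disc\Lambda'/\disc\Lambda}=[\Delta':\overline T]=\frac{p^{a(n-2h)}}{[\overline T:\Delta]}.
\]
Part (a) for $\iota'$ therefore says that $p^{-ah}A_\Delta(p^{2a}X)\sim\delta_a[\Delta':\overline T]\,\vv(X)$. Equivalently,
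\[
A_\Delta(X)\sim\frac{p^{-ah}\delta_a}{[\overline T:\Delta]}\,\vv(X).
\]
In particular $p^{-ah}\delta_a$ is independent of $a$. It is at most $\deg\omega$ by Lemma \ref{lem:isog}.

Finally, $y_P$ depends only on $(V,Q,\hat\ell)$, and under a cover it is multiplied by the ramification index. So Lemma \ref{lem:mu} for $\iota'$ gives
\[
0\le\hgt(\iota')-\delta_a\le2\sum_{P\in C\ \mathrm{supersingular}}y_P.
\]
The right side does not depend on $a$. Hence $p^{-ah}\hgt(\iota_{\Delta,a})$ converges to the constant $p^{-ah}\delta_a$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:end}

\subsection{Removing multiplicities}

\begin{proof}[Proof of Theorem \ref{thm:shimura}(c)]
Let $B(X)$ be the number of pairs $(s,v)$. Let $A^{(r)}(X)$ be the part of $A_{\overline T}(X)$ coming from pairs with $\ell_s(v)\ge r$. The identity $1/\ell=\sum_{r>\ell}1/(r(r-1))$ gives
\[
B(X)=\sum_{r\ge2}\frac{A_{\overline T}(X)-A^{(r)}(X)}{r(r-1)}.
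\]
For fixed $r$, Lemmas \ref{lem:generic} and \ref{lem:tail} show that $A^{(r)}(X)=A_{\Delta_r}(X)+o(X^{n/2})$. By (a), (b) and dominated convergence,
\begin{equation}\label{eq:const}
\lim_{X\to\infty}\frac{B(X)}{\vv(X)}=\sum_{r\ge2}\frac1{r(r-1)}\Big(\delta-\frac{\widehat{\hgt}(\Delta_r)}{[\overline T:\Delta_r]}\Big).
\end{equation}
Each bracket is non-negative. The brackets tend to $\delta>0$, because $\widehat{\hgt}(\Delta_r)\le\deg\omega$ and $[\overline T:\Delta_r]\to\infty$. So the limit is positive.

For $s\in U$ with $N_s\ne0$, let $m(s)$ be the minimum of $Q$ on $N_s\setminus0$. These minima are bounded below by $1/\disc\Lambda$. Hence
\[
\#\{s:m(s)\le Y\}\le B(Y)\ll Y^{n/2}\qquad\text{for all }Y>0,
\]
which includes the required upper bound.

Since $\rk N_s\le n-2h$, a point with $m(s)\le X$ contributes at most $(9X/m(s))^{n/2-h}$ to $B(X)$. So the points with $2^{-i-1}X<m(s)\le2^{-i}X$ contribute
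\[
\ll(2^{-i}X)^{n/2}\,2^{i(n/2-h)}=2^{-ih}X^{n/2}.
\]
There is therefore an $i_0$ such that, for large $X$, at least half of $B(X)$ comes from points with $m(s)>2^{-i_0}X$. Each of these contributes a bounded amount. So there are $\gg X^{n/2}$ of them.
\end{proof}

\subsection{K3 surfaces}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:pairs}]
If $\sX_\eta$ is supersingular, all geometric fibers have Picard rank $22$ \cite{MP15}, and the NL locus is empty. Assume that it has finite height $h$.

We may remove finitely many points of $C_0$, because a non-supersingular fiber has $\rk N_s<n$ and contributes $o(X^{n/2})$ pairs. We may then pass to a finite cover, which multiplies the counts by its separable degree. So assume that the height is constant, and that $\sX$ has a primitive polarization $\xi$ of degree $2d$ and a level structure.

Up to sign, the primitive cohomology lattice is $\mathrm{II}_{18,2}\oplus\langle2d\rangle$. Embed it primitively in $L=\mathrm{II}_{18,2}\oplus E_8$, with complement $\Lambda_0$. The Kuga--Satake construction (\cite[\S5]{MP15}; see also \cite{IIK21}) gives a quasi-finite map from the moduli space to $\sS$. Along it, $\Lambda_0$ consists of special endomorphisms. Up to sign, the construction identifies
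\begin{itemize}
\item the primitive $l$-adic and crystalline cohomology with $\Lambda_0^\perp$ in $\bL_l$ and $\bL_\cris$;
\item $\xi^\perp\subset\Pic(\sX_s)$ with $\Lambda_0^\perp\subset L_s$, at each geometric point $s$.
\end{itemize}
After a further cover we get a non-constant map $\iota$ as in \S\ref{ss:gspin}. Up to isogeny, the two enlarged formal Brauer groups differ by constant \'etale factors. So $\iota$ is split if and only if $\sX$ is.

The lattice $\Pic(\sX_s)$ is saturated in the self-dual lattices $H^2(\sX_s,\Z_l(1))$ and $H^2_\cris(\sX_s)(1)^{\varphi=1}$; for the latter see \cite{Del81}. Likewise $L_s$ is saturated in $\bL_{l,s}$ and $T_s$. Hence $\Pic(\sX_s)/\xi$ and $L_s/\Lambda_0$ have the same description: each consists of the vectors of $\xi^\perp\otimes\Q$ whose realizations lie in the duals of the primitive lattices. Dividing by the generic lattices, we see that the two meanings of $(N_s,Q)$ agree.

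Theorem \ref{thm:main}(a) now follows from Lemma \ref{lem:split}(c). Theorem \ref{thm:main}(b) and the first claim of Theorem \ref{thm:pairs} follow from Theorem \ref{thm:shimura}(c). If $n=2h+1$, each $N_s$ with $s\in U$ is free of rank at most one. Then $B(X)=2\sum_{j\ge1}\#\{s:m(s)\le X/j^2\}$, and M\"obius inversion gives the second claim.
\end{proof}

\begin{thebibliography}{AGHMP18}
\bibitem[AGHMP18]{AGHMP18} F. Andreatta, E. Goren, B. Howard, K. Madapusi Pera, \emph{Faltings heights of abelian varieties with complex multiplication}, Ann. of Math. 187 (2018).
\bibitem[AHS]{AHS} Asvin G., Q. He, A. N. Shankar, \emph{Just-likely intersections on Hilbert modular surfaces}, arXiv:2209.02806.
\bibitem[BZ22]{BZ22} J. H. Bruinier, S. Zemel, \emph{Special cycles on toroidal compactifications of orthogonal Shimura varieties}, Math. Ann. 384 (2022).
\bibitem[CO06]{CO06} C.-L. Chai, F. Oort, \emph{Hypersymmetric abelian varieties}, Pure Appl. Math. Q. 2 (2006).
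\bibitem[Ch18]{Ch18} F. Charles, \emph{Exceptional isogenies between reductions of pairs of elliptic curves}, Duke Math. J. 167 (2018).
\bibitem[dJ98]{dJ98} A. J. de Jong, \emph{Homomorphisms of Barsotti--Tate groups and crystals in positive characteristic}, Invent. Math. 134 (1998).
\bibitem[Del81]{Del81} P. Deligne, \emph{Rel\`evement des surfaces K3 en caract\'eristique nulle}, Lecture Notes in Math. 868 (1981).
\bibitem[Ham19]{Ham19} P. Hamacher, \emph{The product structure of Newton strata in the good reduction of Shimura varieties of Hodge type}, J. Algebraic Geom. 28 (2019).
\bibitem[HMP20]{HMP20} B. Howard, K. Madapusi Pera, \emph{Arithmetic of Borcherds products}, Ast\'erisque 421 (2020).
\bibitem[HP17]{HP17} B. Howard, G. Pappas, \emph{Rapoport--Zink spaces for spinor groups}, Compos. Math. 153 (2017).
\bibitem[Hua26]{Hua26} R. Huang, \emph{Densities of Picard rank jumps for K3 surfaces over global fields}, arXiv:2610.06888.
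\bibitem[IIK21]{IIK21} K. Ito, T. Ito, T. Koshikawa, \emph{CM liftings of K3 surfaces over finite fields and their applications to the Tate conjecture}, Forum Math. Sigma 9 (2021).
\bibitem[JS26]{JS26} R. Jiang, A. N. Shankar, \emph{$S$-integrality for families of ordinary K3 surfaces and algebraicity theorems}, arXiv:2609.25703.
\bibitem[JSY26]{JSY26} R. Jiang, A. N. Shankar, Z. Yang, \emph{Picard rank jumps for families of K3 surfaces in positive characteristic}, arXiv:2603.22678.
\bibitem[Kat79]{Kat79} N. Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque 63 (1979).
\bibitem[Kis17]{Kis17} M. Kisin, \emph{Mod $p$ points on Shimura varieties of abelian type}, J. Amer. Math. Soc. 30 (2017).
\bibitem[MP15]{MP15} K. Madapusi Pera, \emph{The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. 201 (2015).
\bibitem[MP16]{MP16} K. Madapusi Pera, \emph{Integral canonical models for spin Shimura varieties}, Compos. Math. 152 (2016).
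\bibitem[MP19]{MP19} K. Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).
\bibitem[MST22]{MST22} D. Maulik, A. N. Shankar, Y. Tang, \emph{Picard ranks of K3 surfaces over function fields and the Hecke orbit conjecture}, Invent. Math. 228 (2022).
\bibitem[Ogui03]{Ogui03} K. Oguiso, \emph{Local families of K3 surfaces and applications}, J. Algebraic Geom. 12 (2003).
\bibitem[Ogu01]{Ogu01} A. Ogus, \emph{Singularities of the height strata in the moduli of K3 surfaces}, Progr. Math. 195 (2001).
\bibitem[SSTT22]{SSTT22} A. N. Shankar, A. Shankar, Y. Tang, S. Tayou, \emph{Exceptional jumps of Picard ranks of reductions of K3 surfaces over number fields}, Forum Math. Pi 10 (2022).
\bibitem[Tay20]{Tay20} S. Tayou, \emph{On the equidistribution of some Hodge loci}, J. Reine Angew. Math. 762 (2020).
\bibitem[Tay22]{Tay22} S. Tayou, \emph{Picard rank jumps for K3 surfaces with bad reduction}, arXiv:2203.09559.
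\bibitem[Voi03]{Voi03} C. Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.
\end{thebibliography}
\end{document}
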